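\documentclass[letterpaper]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,enumerate,hyperref}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\dtv}{d_{TV}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\Gg}{\mathcal{G}}
\newcommand{\Ii}{\mathcal{I}}
\newcommand{\Jj}{\mathcal{J}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\eps}{\epsilon}
\newcommand{\tp}{^{\mathsf T}}
\DeclareMathOperator{\tr}{tr}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}
\title[Exchangeable arrays and long prime cycles]{Exchangeable arrays, long prime cycles,\\ and random regular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
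\keywords{Random regular graphs, Poisson approximation, prime cycles, local limit theorem, switchings, exchangeable arrays}

\begin{abstract}
The first $r$ spectral moments of a regular graph carry the same information as its numbers of prime cycles of lengths up to $r$. In a random $d$-regular graph on $n$ vertices, these numbers are known to be close in total variation to independent Poisson variables when $r$ is a small multiple of $\log n$. We prove this for $r\le n^c$, where $d\ge3$ is fixed and $c>0$ is an absolute constant. The range is optimal up to the value of $c$. It follows that the first $n^c$ spectral moments obey a joint local limit theorem.

Stein's method with a switching gives the approximation after a small amount of noise is added. To remove the noise, we show that the walk counts between random edges behave like a dense random matrix with independent entries, and we bound the Fourier transform of its determinant.
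\end{abstract}
\maketitle

\section{Introduction}
Let $\lambda_1\ge\dots\ge\lambda_n$ be the adjacency eigenvalues of a $d$-regular graph, and put $q=d-1$. When $f$ is a polynomial, the linear eigenvalue statistic $\sum_i f(\lambda_i)$ counts closed walks, and these can be reduced to \emph{prime cycles}. A prime cycle is a cyclically non-backtracking closed walk that is not a repetition of a shorter one, taken up to starting point and direction. Write $\pi_k$ for the number of prime cycles of length $k$. For given $n$ and $d$, knowing $\pi_k$ for $k\le r$ is the same as knowing all linear eigenvalue statistics of degree at most $r$. This paper concerns the law of these numbers in a uniformly random simple $d$-regular graph, with $d\ge 3$ fixed.

In such a graph, with high probability, all prime cycles of length at most $(1-\eps)\log_q n$ are ordinary cycles \cite[Proposition~12]{Joh}. Bollob\'as \cite{Bol} and Wormald \cite{Wor} proved that the counts of cycles of bounded length converge to independent Poisson variables $\Pi_k$ with means $q^k/2k$. McKay, Wormald, and Wysocka \cite{MWW} used switchings to reach lengths $(\frac12-o(1))\log_q n$. Johnson \cite{Joh} combined switchings with Stein's method and obtained the total variation bound $O(\sqrt r\,q^{3r/2-1}/n)$, which reaches $(\frac23-o(1))\log_q n$ and also allows $d$ to grow. Following \cite{DJPP}, he deduced limit laws for linear eigenvalue statistics. For random lifts, Nagata and Suzuki \cite{NS} recently reached $(1-\eps)\log_q n$. The logarithmic range is what limits the spectral applications of these results, as Lee \cite{Lee} points out. On the other hand, random matrix heuristics predict that $\pi_k$ keeps its Poisson variance for much longer \cite{OS}.

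The proofs just mentioned rely on short cycles being sparse in the graph, which ends at length $\log_q n$. When $k$ is a power of $n$, a typical edge lies on exponentially many prime cycles of length $k$, many of them self-intersecting. A single switching then changes $\pi_k$ by an exponentially large amount. We show that the Poisson approximation holds nonetheless. Theorem~\ref{thm:main} gives an absolute constant $c>0$ such that, for large $n$,
\[
\dtv\bigl((\pi_k)_{3\le k\le n^c},\ (\Pi_k)_{3\le k\le n^c}\bigr)\le n^{-c}.
\]
The approximation is false at length $4n^{1/3}\log n$ (Proposition~\ref{prop:fail}), so a power of $n$ is the correct scale. Our constant $c$ is small, and we do not determine the optimal exponent.

The standard deviation of $\Pi_k$ is about $q^{k/2}$, and total variation sees each count down to its last digit. The theorem therefore contains arithmetic information that no central limit theorem provides. For example, polynomially many coefficients of the characteristic polynomial are jointly equidistributed modulo any fixed odd number (Corollary~\ref{cor:mod}). Also, a typical graph is cospectral with at most a fraction $q^{-n^{2c}/5}$ of all $d$-regular graphs (Corollary~\ref{cor:cospectral}).

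Section~\ref{sec:prelim} sets up generating functions for walks. In Section~\ref{sec:coarse} we prove the Poisson approximation with added noise, and in Section~\ref{sec:smooth} we remove the noise. Section~\ref{sec:eig} contains the consequences for eigenvalues.

\subsection{Exchangeable pairs and exchangeable arrays}
A random switching changes $q^{-k/2}\pi_k$ by about $n^{-1/2}$. We use it as an exchangeable pair, as in \cite{Joh}, to identify the law of $(\pi_k)$ on scales slightly larger than this. The moments that Stein's method requires are easy to compute for bounded lengths. The polynomial method of Chen, Garza-Vargas, Tropp, and van Handel \cite{CGTV} transfers them to polynomial lengths.

It remains to prove that the law of $(\pi_k)$ is nearly invariant under all smaller shifts. This division of a local limit theorem into a weak approximation and a smoothness estimate is standard; see \cite{RR}. For subgraph counts, smoothness is proved by repeated decoupling \cite{Ber,SS}. That argument loses a factor exponential in the degree of the statistic, which here is $n^c$. In a dense random matrix one could instead use the fact that the determinant is quadratic in each row. A row of our matrix, however, has only $O(\log n)$ bits of entropy, while the law that we want to approximate has about $n^{2c}$ bits.

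The main idea is to find a dense matrix inside the sparse graph. Choose edges at random, and for each two of them record the numbers of non-backtracking walks of all lengths up to $n^c$ between them. This is an exchangeable array whose entries have entropy $O(n^{2c})$. After we condition on a polynomial number of its rows, polynomially many other entries become nearly independent. This is a quantitative form of the Aldous--Hoover theorem \cite{Ald,Hoo} (compare \cite{DTV}), and we prove it by the pinning argument of \cite{Mon,RT}. A resampling of tree boundaries, in the spirit of \cite{BHY}, shows that the entries remain random after the conditioning. We can then express the prime cycle counts through the determinant of a matrix with independent blocks. One decoupling, as in \cite{CTV}, reduces the problem to the bias of a bilinear form. We bound this bias by an induction whose losses add rather than multiply in the exponent (Lemma~\ref{lem:bias}).

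\section{Preliminaries}\label{sec:prelim}
We work in the pairing model. There are $N=nd$ half-edges, $d$ at each vertex, and $N$ is even. A uniformly random perfect matching $\tau$ of the half-edges defines a multigraph with adjacency matrix $A$. Conditioned on $\pi_1=\pi_2=0$, it is a uniformly random simple $d$-regular graph. We identify $\tau$ with its permutation matrix.

Put $K=\lfloor n^c\rfloor$. The letter $C$ denotes an absolute constant that does not depend on $c$ and may change from line to line. Constants in $O(\cdot)$ may depend on $d$, and $n$ is large in terms of $d$. A quantity is \emph{moderate} if it is at most a fixed power of $K$, with an exponent independent of $c$ and $d$. Only finitely many such exponents occur in the proof of Theorem~\ref{thm:main}. We choose $c$ last, so small that every moderate quantity is at most $n^{1/10}$. All estimates hold with the same $K$ for pairings on $n-o(n)$ vertices.

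Let $R=\ZZ[u]/(u^{K+1})$. We identify $\ZZ^K$ with $uR$, so that $\pi=\sum_{k=1}^K\pi_ku^k$ and $\Pi=\sum_{k=1}^K\Pi_ku^k$. For a truncated series with real coefficients, put
\[
\Bigl\|\sum_k a_ku^k\Bigr\|=\sum_k q^{-k/2}|a_k|.
\]
The norm of a $2\times2$ matrix of series is the sum of the norms of its entries. Both norms are submultiplicative. For a series or a matrix of series, $O(\eps)$ means that every entry has norm $O(\eps)$.

The map $\Ee(a)=\prod_{k\le K}(1-u^k)^{a_k}$ is an isomorphism from the additive group $uR$ to the multiplicative group $1+uR$. Call a matrix over $R$ \emph{even} if it is symmetric and its diagonal entries lie in $2R$. Let $J=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$.

\begin{lemma}\label{lem:algebra}
\begin{enumerate}[(a)]
\item Let $a\in uR$ and $\eps\le1/10$. If $\|a\|\le\eps$ or $\|\Ee(a)-1\|\le\eps$, then $\Ee(a)=1-a+O(\eps^2)$.
\item If $x\in1+uR$ and $w\in uR$, then $x^2-4w$ has a square root in $1+uR$.
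\item Inverses and Schur complements of even matrices are even. If an even $2s\times2s$ matrix $M$ is congruent to $\operatorname{diag}(J,\dots,J)$ modulo $u$, then $(-1)^s\det M$ is a square in $1+uR$.
\end{enumerate}
\end{lemma}
\begin{proof}
An element of $R$ of norm at most $\eps$ contains only monomials $u^k$ with $q^{-k/2}\le\eps$. A real series $f$ in such monomials satisfies $\|f(u^i)\|\le\eps^{i-1}\|f\|$. Part (a) follows by applying this to $\log\Ee(a)=-\sum_{i\ge1}a(u^i)/i$ or to its M\"obius inversion. Part (b) holds because $\sqrt{1-4z}\in\ZZ[[z]]$. If $M$ is even, then $v\tp Mv\in2R$ for every vector $v$. Since $M^{-1}=(M^{-1})\tp MM^{-1}$, this proves the first claim in (c). For the second, eliminate the $2\times2$ diagonal blocks in turn. Each pivot has determinant $-(x^2-4w)$ with $x$ and $w$ as in (b).
\end{proof}

Our noise is $\zeta_\sigma=\sum_{k=1}^K(\xi_k-\xi_k')u^k$, where the $\xi_k$ and $\xi_k'$ are Poisson with mean $\sigma^2q^k$ and independent of each other and of everything else. Shifting a Poisson variable of mean $\lambda$ by one changes its law by at most $\lambda^{-1/2}$ in total variation. Hence
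\begin{equation}\label{eq:noise}
\E\|\zeta_\sigma\|\le2K\sigma,\qquad \dtv(\zeta_\sigma,\zeta_\sigma+a)\le\|a\|/\sigma\quad(a\in uR).
\end{equation}
Splitting a Poisson variable into three independent parts shows also that, for $p\le3$, the $p$th difference of its mass function has $\ell^1$ norm $O(\lambda^{-p/2})$.

Let $V_{ab}=1$ if $a$ and $b$ are distinct half-edges at the same vertex, and $V_{ab}=0$ otherwise. The $(a,b)$ entry of $W^{(k)}=V(\tau V)^{k-1}$ counts the non-backtracking walks that enter a vertex through $a$, make $k$ visits to vertices, and leave through $b$. This matrix has row sums $q^k$. It is even, since it has the form $X\tp VX$ or $X\tp\tau X$ with $X$ integral. Working modulo $u^{K+1}$, put
\[
W=\sum_{k\ge1}W^{(k)}u^k=(I-uV\tau)^{-1}uV,\qquad
\widetilde W=W-\frac{qu}{N(1-qu)}\1\1\tp.
\]
Since $\tr(V\tau)^k=\sum_{j\mid k}2j\pi_j$, the Ihara--Bass formula \cite{Bas} reads
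\begin{equation}\label{eq:ihara}
Z:=\det(I-uV\tau)=\Ee(2\pi)=(1-u^2)^{N/2-n}\det(I-uA+qu^2I).
\end{equation}
Let $\mu_d$ be the Kesten--McKay law on $[-2\sqrt q,2\sqrt q]$, and define polynomials by $\Gamma_k(2\sqrt q\cos t)=2\cos kt$. An equivalent form of the formula \cite[Proposition~32]{DJPP} is that for all $k\ge1$,
\begin{equation}\label{eq:trace}
\sum_{i=1}^n\Gamma_k(\lambda_i)-n\int\Gamma_k\,d\mu_d=q^{-k/2}\sum_{j\mid k}2j\pi_j.
\end{equation}

Let $h_1,h_2,\dots$ be independent uniform half-edges. \emph{Site} $\alpha$ is the ordered pair $(h_\alpha,\tau h_\alpha)$. Let $Y_{\alpha\beta}$ and $\widetilde Y_{\alpha\beta}$ be the $2\times2$ blocks of $W$ and $\widetilde W$ with rows from site $\alpha$ and columns from site $\beta$. We call $Y$ the \emph{array} of $\tau$. The joint law of $\pi$ and $Y$ is invariant under permutations of the sites.

We will twice build a random graph from a slightly smaller one. Let $F$ be a forest with a moderate number $|F|$ of vertices. Each vertex carries $d$ half-edges, and $s$ of the half-edges of $F$ are unmatched, or \emph{free}. Let $\tau_0$ be a uniform pairing on $n-2|F|$ vertices, with $N_0$ half-edges and determinant $Z_0$. To \emph{insert} $F$, cut the edges at sites $1,\dots,s$ of $\tau_0$. Join $h_\alpha$ to the $\alpha$th free half-edge of one copy of $F$, and join $\tau_0h_\alpha$ to the $\alpha$th free half-edge of a second copy.

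Define a block matrix $\Sigma$ on these sites by $\Sigma_{\alpha\alpha}=J$. For $\alpha\ne\beta$, put $\Sigma_{\alpha\beta}=-u^tI$ if the free half-edges $\alpha$ and $\beta$ are joined in $F$ by a path with $t$ vertices, and $\Sigma_{\alpha\beta}=0$ if they are not joined. We allow a moderate number of further, uncut sites, and extend $\Sigma$ to them by zero.

\begin{lemma}\label{lem:insert}
Let $Y$ be the array of $\tau_0$ on the cut and uncut sites.
\begin{enumerate}[(a)]
\item Mark the uncut sites and a fixed half-edge in each component of the first copy of $F$. There is a coupling under which, with probability at least $1-n^{-1/2}$, the insertion is defined and its result is isomorphic to a uniform pairing on $n$ vertices with independent uniform marks.
\item The new graph has $Z=Z_0\det(I+\Sigma Y)$. The restriction of its matrix $W$ to the half-edges of the sites is $Y(I+\Sigma Y)^{-1}$.
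\item There is a deterministic vector $\omega=O(s)$ over $R$ with $\Sigma\1=(1-qu)\omega$. Hence $\Sigma Y=\Sigma\widetilde Y+quN_0^{-1}\omega\1\tp$.
\end{enumerate}
\end{lemma}
\begin{proof}
In a uniform pairing on $n$ vertices, grow the components of two copies of $F$ from independent uniform half-edges, revealing one pair at a time. Except with probability $1/n$ times a moderate factor, there are no collisions, no two free half-edges are paired, and the further marks avoid the forest and its neighbors. Conditionally, the rest of the pairing is uniform subject to these restrictions. Deleting the forest and joining the partners of corresponding free half-edges reverses the insertion. This proves (a).

A non-backtracking walk that enters a tree is determined, until it leaves, by the half-edge through which it leaves. So walks in the new graph, observed on the old half-edges, are counted by replacing $\tau_0$ with $\tau_0-\Sigma$. No prime cycle lies within the forest. Thus $Z=\det(I-uV(\tau_0-\Sigma))$, and the new walk matrix on the old half-edges is $(I-uV(\tau_0-\Sigma))^{-1}uV$. Factoring out $I-uV\tau_0$ gives (b).

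For a free half-edge $a$, let $\omega_a=\sum_vu^{\operatorname{dist}(a,v)}$, summed over the vertices of its component. Each vertex has $q$ half-edges pointing away from $a$, and each of them is free or leads to a further vertex. So $qu\omega_a$ equals $\omega_a-1$ plus the sum of $u^t$ over the paths from $a$ to other free half-edges. This is (c), with $\omega=0$ on the uncut sites.
\end{proof}

\section{Poisson approximation with noise by Stein's method}\label{sec:coarse}
\subsection{Polynomial method background}
Let $\tau'=(h_1\,h_2)\tau(h_1\,h_2)$. This is a random switching of two edges, and $(\tau,\tau')$ is an exchangeable pair. Let $\tau''=(h_3\,h_4)\tau(h_3\,h_4)$ be a second switching. A \emph{monomial of length $L$} is a product of at most four factors, each a trace or an $(h_i,h_j)$ entry, with $i,j\le4$, of a word of length at most $L$ in $V,\tau,\tau',\tau''$. The following is the argument of \cite{CGTV}, adapted to the pairing model.

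\begin{lemma}\label{lem:transfer}
Let $\Phi(n)$ be the expectation of a linear combination of monomials of length $L\ge2$, with coefficients in the span of $n^{-10},\dots,n^{10}$. Suppose that $|\Phi(n)|\le\Lambda n^{10}$ for all even $n$, and that $\limsup_{n\to\infty}|\Phi(n)|\le\eps$. Then $|\Phi(n)|\le\eps+O(\Lambda L^C/n)$ whenever $n\ge L^C$ and $nd$ is even.
\end{lemma}
\begin{proof}
Expand each monomial as a sum over tuples of half-edges. Group the tuples according to which entries are equal and which share a vertex. The size of a group is a polynomial in $n$ of degree $O(L)$. The probability that $\tau$ contains $j$ given disjoint pairs is $\prod_{i\le j}(N-2i+1)^{-1}$. With $x=1/n$, it follows that for $N\ge8L$,
\[
x^{10}\Phi(n)=\frac{f(x)}{g(x)},\qquad g(x)=\prod_{i\le4L}\Bigl(1-\frac{(2i-1)x}{d}\Bigr),
\]
where $f$ is a Laurent polynomial. By hypothesis $|f(1/n)|\le\Lambda$ for even $n\ge8L$. So $f$ is a polynomial, of degree at most some $D$ with $8L\le D=O(L)$.

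Let $x_0=1/(4D^2)$. Every point of $[0,x_0]$ is within $x_0^2$ of some $1/n\le x_0$ with $n$ even. Markov's inequality $\|f'\|_\infty\le2D^2x_0^{-1}\|f\|_\infty$ on this interval gives $\|f\|_\infty\le\Lambda+\frac12\|f\|_\infty$, and then $\|f^{(j)}\|_\infty=O(\Lambda L^{4j})$ for $j\le11$. The $j$th derivative of $1/g$ is $O(L^{2j})$ there. Since $\Phi$ is bounded at infinity, the Taylor series of $f/g$ at zero begins with a multiple of $x^{10}$, whose coefficient is at most $\eps$ in absolute value. Taylor's theorem with remainder of order $11$ finishes the proof.
\end{proof}

In applying the lemma we freeze $K$ and let $n$ vary. The bound for all $n$ comes from cutting off large eigenvalues. Let
\[
I_i=\{x:|x|\le2\sqrt q+iK^{-2}\},\qquad \Gg=\{\tau:\lambda_2,\dots,\lambda_n\in I_1\}.
\]
For $i=0,1$, there is a polynomial $\chi_i$ of degree $O(K^4)$ that maps $[-d,d]$ to $[0,1]$, is at least $1-e^{-K^2}$ on $I_i$, and is at most $e^{-K^2}$ on $[-d,d]\setminus I_{i+1}$. Indeed, Jackson's theorem achieves the bounds $2/3$ and $1/3$ with degree $O(K^2)$, and we compose with $t\mapsto\P[\operatorname{Bin}(20K^2,t)>10K^2]$. We call a quantity \emph{negligible} if it is at most $e^{-K^2/2}$ in absolute value.

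\subsection{Counting switchings and walks}
For bounded lengths, the switching acts like an immigration-death process. This is the observation behind \cite{Joh}.

\begin{lemma}\label{lem:fixed}
Fix $L$ and let $n\to\infty$. The joint moments of $(\pi_k)_{k\le L}$ converge to those of $(\Pi_k)_{k\le L}$. The change in this vector from $\tau$ to $\tau'$ is bounded. For $z\ne0$, up to an error whose moments all tend to zero,
\[
\frac N4\P[\text{the change is }z\mid\tau]=
\begin{cases}q^k/2&\text{if $z$ is the $k$th unit vector,}\\ k\pi_k&\text{if $-z$ is the $k$th unit vector,}\\0&\text{otherwise.}\end{cases}
\]
\end{lemma}
\begin{proof}
The counts of cycles of bounded length converge with all moments to Poisson variables \cite{Bol,Wor}. With high probability, no two such cycles lie within a given bounded distance of each other. In that case the prime cycles of length at most $L$ are disjoint ordinary cycles. Let $X$ be the number of half-edges within distance $10L$ of a cycle of length at most $10L$. It has bounded moments. Both $\pi_k$ and the left side of the display are $O_L(1+X)$, which gives the necessary uniform integrability. The change is bounded because the degrees are.

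Discard the $X^2$ choices of $(h_1,h_2)$ in which both half-edges are among those counted by $X$. In every other choice, one of them has a tree neighborhood. The switching then creates a short prime cycle exactly when a short path joins $h_1$ to $\tau h_2$ or $h_2$ to $\tau h_1$, avoiding both old edges. It creates just one, and there are $2q^kN+O_L(X)$ choices for which its length is $k$. It destroys a short prime cycle exactly when $h_1$ or $h_2$ lies on one. When these cycles are disjoint, this gives $4k\pi_kN+O_L(X^2)$ choices for length $k$.
\end{proof}

Put $w_k=q^{-k/2}(\pi_k-q^k/2k)$ and $\Delta_k=(w_k(\tau')-w_k(\tau))\1\{\tau,\tau'\in\Gg\}$.

\begin{prop}\label{prop:switch}
We have $\P[\Gg^c]\le K^C/n$. For $j,k\le K$,
\begin{align}
\E\Bigl[\bigl|\tfrac N4\E[\Delta_k\mid\tau]+kw_k\bigr|;\,\Gg\Bigr]&\le K^Cn^{-1/2},\label{eq:s1}\\
\E\Bigl[\bigl|\tfrac N4\E[\Delta_j\Delta_k\mid\tau]-\1\{j=k\}(1+kq^{-k/2}w_k)\bigr|;\,\Gg\Bigr]&\le K^Cn^{-1/2},\label{eq:s2}\\
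N\E\Delta_k^2=O(1),\qquad N\E\bigl[\Delta_j^2\bigl(\Delta_k^2-\1\{j=k\}q^{-k}\bigr)\bigr]&\le K^C/n.\label{eq:s3}
\end{align}
\end{prop}
\begin{proof}
For a polynomial $g$, let $\Ll(g)=\sum_{i\ge2}g(\lambda_i)-n\int g\,d\mu_d$. Then $\Ll(1)=-1$, and \eqref{eq:trace} gives
\[
\Ll(\Gamma_k)=\sum_{j\mid k}2jq^{(j-k)/2}w_j+O(1),
\]
where the last term is a constant independent of $n$. By M\"obius inversion, for $k\le K$ we have $w_k=\Ll(g_k)$, where $g_k$ has degree $k$, is $O(1)$ on $I_2$, and is $O(q^K)$ on $[-d,d]$. Define
\[
w_k^*=\Ll(g_k\chi_1),\qquad \Delta_k^*=w_k^*(\tau')-w_k^*(\tau),\qquad\psi=\Ll(1-\chi_0).
\]
These are $O(n)$ for every pairing of every size. The polynomials $g_k(1-\chi_1)$ and $1-\chi_0$ are $O(e^{-K^2})$ on $I_0$, and so are their coefficients in the basis $(\Gamma_j)$. Hence $w_k^*-w_k$ and $\psi$ are affine functions of $w_1,\dots,w_L$, with $L=O(K^4)$ and with coefficients at most $K^Ce^{-K^2}$.

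Consider $\E\psi$ and $N\E[(\Delta_k^*)^2\psi]$. Consider also the mean squares of the expressions inside the absolute values in \eqref{eq:s1} and \eqref{eq:s2}, and the expectations in \eqref{eq:s3}, all with starred variables and without restriction to $\Gg$. Let $B$ be the incidence matrix of half-edges and vertices. Since $A=B\tp\tau B$ and $BB\tp=V+I$, all these quantities have the form required in Lemma~\ref{lem:transfer}, with $\Lambda\le K^C$; we use $\tau''$ to square a conditional expectation. By Lemma~\ref{lem:fixed}, their limits as $n\to\infty$ with $K$ frozen are negligible, except that $N\E(\Delta_k^*)^2$ has limit $4$ up to a negligible error. Here we use that each moment of the limit of $w_j$ is bounded uniformly in $j$. So at the original value of $n$, each quantity is within $K^C/n$ of $0$, or of $4$.

At this value of $n$, the difference $w_k^*-w_k$ is negligible on $\Gg$, and $\1_{\Gg^c}\le2\psi$ up to a negligible error. This bounds $\P[\Gg^c]$. Let $\mathcal B$ be the event that $\tau$ or $\tau'$ lies outside $\Gg$. By exchangeability and then Cauchy--Schwarz,
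\[
N\E[(\Delta_k^*)^2;\,\mathcal B]\le K^C/n,\qquad N\E[|\Delta_k^*|;\,\mathcal B]\le K^Cn^{-1/2}.
\]
These bounds let us replace $\Delta_k^*$ by $\Delta_k$ in each estimate.
\end{proof}

We need similar estimates for walks between sites. Write $x^{(k)}_{ab}=q^{-k/2}(W^{(k)}_{ab}-q^k/N)$.

\begin{prop}\label{prop:walks}
Let $a$ and $b$ each be one of the symbols $h_1,\tau h_1,h_2,\tau h_2$, and let $j,k\le K$. Then
\begin{equation}\label{eq:w1}
\E\bigl[(x^{(k)}_{ab})^2;\,\Gg\bigr]\le K^C/n.
\end{equation}
Put $x=x^{(j)}_{h_3a}$ and $x'=x^{(k)}_{h_3b}$. Let $\iota=1$ if $j=k$ and $a,b$ are the same symbol, and let $\iota=0$ otherwise. Then
\begin{align}
\E\bigl[(N\E[xx'\mid\tau,h_1,h_2]-\iota)^2;\,\Gg\bigr]&\le K^C/n,\label{eq:w2}\\
\E\bigl[(xx'-\iota q^{-k/2}x)^2;\,\Gg\bigr]&\le K^C/n^2.\label{eq:w3}
\end{align}
\end{prop}
\begin{proof}
Drop the restriction to $\Gg$, multiply the three left sides by $N$, $1$, and $N$, and let $n\to\infty$ with $K$ frozen. Centering terms of order $1/n$ do not affect the limits. With high probability, the edges of $h_1$ and $h_2$ have large disjoint tree neighborhoods. The columns $W^{(k)}_{\cdot b}$ are then indicators of disjoint sets of sizes $q^k$. So the second and third limits are zero, and the first is $1$ if $a$ and $b$ come from different sites.

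Suppose that $a$ and $b$ come from the same site. Then $W^{(k)}_{ab}\ne0$ requires a cycle of some length $i$ at some distance $i'$ from the site, with $i+i'\le k+1$. For given $i$ and $i'$ this has probability $O(q^{i+i'}/n)$. The walk count is $O(1)$ if the neighborhood contains one cycle, and two cycles occur with probability $O_K(n^{-2})$. So the first limit is $O(k^2)$.

We now cut off the spectrum. The Woodbury identity, applied with $V=BB\tp-I$, gives
\[
W=\frac{u^2\tau-uI}{1-u^2}+\frac u{1-u^2}(I-u\tau)B(I-uA+qu^2I)^{-1}B\tp(I-u\tau).
\]
The inverse here is the generating function of the Chebyshev polynomials of the second kind. Thus $q^{-k/2}W^{(k)}$ is a bounded combination of $I$ and $\tau$ plus four terms $\tau^iBg(A)B\tp\tau^{i'}$. Each $g$ has degree at most $K$, is $O(K)$ on $I_2$, and is $O(q^K)$ on $[-d,d]$. Centering removes from each term its component along $\1$; in particular it replaces $g(A)$ by $g(A)-g(d)\1\1\tp/n$.

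Let $P_l$ be the polynomial such that $q^{l/2}P_l(A)$ counts non-backtracking walks with $l$ edges. These polynomials are orthogonal in $L^2(\mu_d)$ with norms at least one. So $g(1-\chi_1)=\sum_l\eps_lP_l$ with $\eps_l=O(Ke^{-K^2})$. In the centered formula, replace each $g$ by
\[
g^*=g-\sum_{l\ge2}\eps_lP_l=g\chi_1+\eps_0P_0+\eps_1P_1.
\]
The new entries are $O(K)$ for every pairing of every size. At the original $n$ they differ negligibly from the old ones on $\Gg$. For $l\ge2$ and endpoints $v,v'$ of the two sites, the count above gives $\limsup N\E P_l(A)_{vv'}^2=O(l^2)$. Also $\sum_vP_l(A)_{vv'}^2=O(1)$ when $v'$ has a tree neighborhood of radius $l$. So the replacement changes the three limits negligibly, and Lemma~\ref{lem:transfer} proves the estimates.
\end{proof}

\subsection{Applying Stein's method}
Counts of short cycles move by single units, and counts of long ones move by large amounts. The following Taylor expansion treats both at once. Let $\nabla_i$ be the forward difference in coordinate $i$.

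\begin{lemma}\label{lem:taylor}
Let $f$ be a function on $\NN^D$, and give coordinate $i$ a scale $\eps_i>0$. Suppose that applying any one, two, or three of the operators $\eps_i^{-1}\nabla_i$ to $f$ gives a function bounded by $\Lambda$. For every $x$ there is a quadratic polynomial $p_x$, with no constant term and with coefficients $O(\Lambda)$, such that for $x+z\in\NN^D$ and $\bar z_i=\eps_iz_i$,
\[
|f(x+z)-f(x)-p_x(\bar z)|\le\Lambda\sum_{i,j,l}|\bar z_l|\sqrt{\bar z_i^2\bigl(\bar z_j^2-\1\{i=j\}\eps_i^2\bigr)}.
\]
\end{lemma}
\begin{proof}
Let $f_i(t)$ be the change in $f$ when only coordinate $i$ of $x$ is increased by $t$. If $x_i=0$, define $f_i(-1)$ so that the third difference at $-1$ vanishes. Interpolate $f_i$ by a quadratic at $-1,0,1$. The error at $t$ is at most $\Lambda\eps_i^3|t^3-t|$, and $|t^3-t|\le|t|\sqrt{t^2(t^2-1)}$ for integers $t$.

By telescoping, $f(x+z)-f(x)-\sum_if_i(z_i)$ is a sum over $i<j$ of $z_iz_j$ times an average of $\nabla_i\nabla_jf$ over points between $x$ and $x+z$. Replacing each average by $\nabla_i\nabla_jf(x)$ costs at most $\Lambda|\bar z_i\bar z_j|\sum_l|\bar z_l|$.
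\end{proof}

\begin{prop}\label{prop:coarse}
For $0<\sigma\le1$, we have $\dtv(\pi+\zeta_\sigma,\Pi+\zeta_\sigma)\le K^C/(\sigma\sqrt n)$.
\end{prop}
\begin{proof}
We use the generator approach of \cite{Bar}. Fix a set $S$ and let $h(x)=\P[x+\zeta_\sigma\in S]$. Let $\mathcal P_t$ be the semigroup, and $\mathcal A$ the generator, of the process on $\NN^K$ in which particles of type $k$ arrive at rate $q^k/2$ and each die at rate $k$. The function $f=-\int_0^\infty(\mathcal P_th-\E h(\Pi))\,dt$ solves $\mathcal Af=h-\E h(\Pi)$.

We have $\nabla_k\mathcal P_t=e^{-kt}\mathcal P_t\nabla_k$. The number of new particles of type $k$ alive at time $t$ is Poisson with mean at least $q^k\min(t,1)/4K$. We may let differences act on the law of these variables or on that of $\zeta_\sigma$. With scales $\eps_k=q^{-k/2}$, the scaled differences of $\mathcal P_th$ of order $1\le p\le3$ are therefore
\[
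O\Bigl(e^{-t}\min\bigl(\sigma^{-1},\sqrt{K/\min(t,1)}\bigr)^p\Bigr).
\]
Integrating, we see that Lemma~\ref{lem:taylor} applies to $f$ with $\Lambda=O(K^{3/2}/\sigma)$.

Let $a_k$ and $b_k$ be the coefficients of $\bar z_k$ and $\bar z_k^2$ in $p_\pi$. The expansion is exact for unit steps, so
\[
\mathcal Af(\pi)=\sum_k\bigl(-ka_kw_k+b_k(1+kq^{-k/2}w_k)\bigr).
\]
By exchangeability, $\frac N4\E[f(\pi(\tau'))-f(\pi(\tau));\,\tau,\tau'\in\Gg]=0$. Expand this difference by Lemma~\ref{lem:taylor}. By \eqref{eq:s1} and \eqref{eq:s2}, the quadratic polynomial contributes $\E[\mathcal Af(\pi);\Gg]$ up to an error $\Lambda K^Cn^{-1/2}$. By \eqref{eq:s3} and Cauchy--Schwarz, the remainder contributes at most $\Lambda K^Cn^{-1/2}$. Since $|\mathcal Af|\le1$ and $\P[\Gg^c]\le K^C/n$, the result follows.
\end{proof}

The array has a similar approximation. A \emph{shifted Poisson law} is a translate of the law on $2\times2$ matrices over $uR$ under which all $4K$ coefficients are independent and those of $u^k$ are Poisson with mean $q^k/N_0$, for some $N_0\sim N$. Let $\zeta$ be a $2\times2$ matrix of independent copies of $\zeta_\sigma$, and write $\nu*\zeta$ for the convolution of a law $\nu$ with the law of $\zeta$.

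\begin{prop}\label{prop:array}
Let $m$ and $Q$ be moderate, let $\sigma=n^{-1/2}/Q$, and let the $\zeta_{\alpha\beta}$ be independent copies of $\zeta$. There is a shifted Poisson law $\nu$ such that $(Y_{\alpha\beta}+\zeta_{\alpha\beta})_{\alpha\le m<\beta\le2m}$ is within $1/Q$ in total variation of an array of independent blocks with law $\nu*\zeta$.
\end{prop}
\begin{proof}
Let $j$ be an integer, chosen below, with $q^j$ moderate. Join the roots of two complete $q$-ary trees, each with $j$ levels of vertices, by a central edge. Let $F$ consist of $m$ copies of this tree, and insert it into $\tau_0$. By Lemma~\ref{lem:insert}(a), we may use the central edges of the first copy of $F$ as the row sites and $m$ uncut sites as the column sites. For a half-edge $a$ of a row site and $b$ of a column site,
\[
W_{ab}=u^j\sum_{l=1}^{q^j}W_{h(a,l),\,b},
\]
where the $h(a,l)$ are the half-edges of $\tau_0$ attached to the tree at $a$. They are independent and uniform.

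We first replace $W$ on the right by the walk matrix $W^0$ of $\tau_0$. Let $Y^0=\widetilde Y^0+p\1\1\tp$ be the array of $\tau_0$, where $p=qu/(N_0(1-qu))$. By \eqref{eq:w1}, with probability $1-1/4Q$ all entries of $\widetilde Y^0$ have norm at most a moderate multiple of $n^{-1/2}$. By Lemma~\ref{lem:insert}(c), so do those of $\Sigma Y^0$. With $\kappa=qu\,\1\tp\omega/N_0$, the same lemma gives
\[
\1\tp(I+\Sigma Y^0)=(1+\kappa)\1\tp+(1-qu)\omega\tp\widetilde Y^0.
\]
Multiply by $p(1+\kappa)^{-1}(I+\Sigma Y^0)^{-1}$ and use $p(1-qu)=qu/N_0$. We find that $Y^0(I+\Sigma Y^0)^{-1}$ equals $\widetilde Y^0+p(1+\kappa)^{-1}\1\1\tp$ up to a moderate multiple of $1/n$. By Lemma~\ref{lem:insert}(b),
\[
W_{ab}=u^j\sum_lW^0_{h(a,l),\,b}+g+O(n^{-3/4})
\]
for one deterministic series $g$. The other two main terms are integral, so we may take $g\in R$. By \eqref{eq:noise}, once the noise is added, dropping the error term costs $O(m^2Qn^{-1/4})$ in total variation.

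Next we use Lindeberg's argument. Condition on $\tau_0\in\Gg$ and on the column sites. One at a time, replace each of the $2mq^j$ independent vectors
\[
X=\bigl(W^{0,(k)}_{h(a,l),\,b}\bigr)_{b,\;k\le K-j}
\]
by a vector of independent Poisson variables with the same means $q^k/N_0$. The probability that the noisy array lies in a given set is a function of $X$. Lemma~\ref{lem:taylor} applies to it with scales $q^{-(k+j)/2}/\sigma$ and $\Lambda=O(1)$. Expand it about $\lfloor\E X\rfloor$. In the notation of Proposition~\ref{prop:walks}, each scaled increment is
\[
\bar z=q^{-j/2}Q\sqrt n\,(x+\delta),\qquad 0\le\delta\le\min\bigl(N_0^{-1/2},\,q^{k/2}/N_0\bigr).
\]
The linear terms have the same conditional mean for $X$ and its replacement. By \eqref{eq:w2}, the quadratic terms differ on average by at most $(mKQ)^Cq^{-j}n^{-1/2}$. For the remainders, use $\sqrt{z^2(z^2-1)}\le2|z(z-1)|$ for $z\in\ZZ$. Estimates \eqref{eq:w1} and \eqref{eq:w3} hold for the Poisson vector too, so Cauchy--Schwarz bounds both remainders on average by $(mKQ)^Cq^{-3j/2}$.

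The total cost is at most $(mKQ)^C(n^{-1/2}+q^{-j/2})$, which is below $1/4Q$ for a suitable moderate $q^j$. After the replacements, the coefficients of $u^k$ for $k>j$ are independent Poisson variables with mean $q^k/N_0$. Supplying such variables for $k\le j$ costs $O(m^2q^j/n)$.
\end{proof}

\section{Removing the noise}\label{sec:smooth}
A \emph{frequency} is an additive homomorphism from $R$, or from the $2\times2$ matrices over $R$, to $\RR/\ZZ$. Write $e(t)=\exp(2\pi it)$, and let $E_{ab}$ be the matrix units. The size of a frequency is
\[
|\Theta|=\sup_{X\ne0}\frac{\|\Theta(X)\|_{\RR/\ZZ}}{\|X\|}=\max_{k,a,b}\,q^{k/2}\|\Theta(u^kE_{ab})\|_{\RR/\ZZ}\le q^{K/2},
\]
and similarly for a frequency on $R$. Suppose that $|\Theta|\ge q^{t/2}$ and that the maximum is attained at $u^kE_{ab}$. Then $k\ge t$. Testing on $u^{k-t}E_{a'b}$ shows that for any $a'$ and either sign,
\begin{equation}\label{eq:mult}
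\|D\pm u^tE_{aa'}\|\le\tfrac12q^{-t/2}\quad\Longrightarrow\quad
\tfrac12q^{-t/2}|\Theta|\le|\Theta(D\,\cdot)|\le\tfrac32q^{-t/2}|\Theta|.
\end{equation}
The same holds for $\Theta(\cdot\,D)$, with $E_{b'b}$ in place of $E_{aa'}$.

Throughout this section, $T$ is a moderate integer with $T\ge K^{C_0}$, where $C_0\ge100$ is a large absolute constant. Constants written $C$ do not depend on the choice of $T$. Let $\ell$ be the largest integer with $q^\ell\le nK^{-6}$.

\subsection{Making the array independent}
In the next proposition no noise is added. The blocks are independent down to their last digits, although we know only coarse information about their laws.

\begin{prop}\label{prop:indep}
Let $s\le T^2$, and let $Q\ge T^{20}$ be moderate. The joint law of $\pi$ and $(Y_{\alpha\beta})_{\alpha,\beta\le s}$ is within $1/T$ in total variation of a mixture of laws of the following kind. The matrix $Y$ is even with entries in $uR$. The vector $\pi$ and the diagonal blocks are deterministic, and the blocks above the diagonal are independent. Moreover:
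\begin{enumerate}[(a)]
\item Every entry of $\widetilde Y$ has norm at most $T^7n^{-1/2}$.
\item If $\alpha\ne\beta$ and $T^{-1/3}\le|\Theta|/\sqrt n\le Q^{1/2}$, then $|\E e(\Theta(Y_{\alpha\beta}))|\le1-T^{-3/4}$.
\item If $\alpha\ne\beta$ and $Y'_{\alpha\beta}$ is an independent copy of $Y_{\alpha\beta}$, then for all $a,b$,
\[
\P\bigl[\|Y_{\alpha\beta}-Y'_{\alpha\beta}-u^\ell E_{ab}\|\le q^{-\ell/2}/K\bigr]\ge K^{-7}.
\]
\end{enumerate}
\end{prop}
\begin{proof}
Add further independent sites $-1,-2,\dots$. Let $\mathcal D_r(\alpha,\beta)$ consist of $\pi$ and all blocks among the sites $\alpha,\beta,-1,\dots,-r$, except for $Y_{\alpha\beta}$ and its transpose. A block takes $e^{O(K^2)}$ values, and so does $\pi$. Hence the conditional entropy
\[
H_r=H\bigl(Y_{12}\mid\mathcal D_r(1,2)\bigr)
\]
is $O(K^2)$. It is also nonnegative and nonincreasing in $r$. So there is a moderate $r$ with $H_r-H_{r+s}\le(sQ)^{-2}$.

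Let $\mu_{\alpha\beta}$ be the conditional law of $Y_{\alpha\beta}$ given $\mathcal D_r(\alpha,\beta)$. Let $\mathcal D$ be the union of the data $\mathcal D_r(\alpha,\beta)$ over $1\le\alpha<\beta\le s$. By exchangeability, the entropy of one block $Y_{\alpha\beta}$ given $\mathcal D$ and all the other blocks above the diagonal is $H_{r+s-2}$. By the chain rule, the expected relative entropy of the law of $(Y_{\alpha\beta})_{\alpha<\beta\le s}$ given $\mathcal D$, with respect to $\bigotimes\mu_{\alpha\beta}$, is
\[
\binom s2H_r-H\bigl((Y_{\alpha\beta})_{\alpha<\beta\le s}\mid\mathcal D\bigr)\le\binom s2(H_r-H_{r+s-2})\le Q^{-2}.
\]
By Pinsker's inequality, the expected total variation distance is at most $1/Q$.

We next show that the conditioning hardly changes the noisy law of a block. Apply Proposition~\ref{prop:array} with $m=\lceil K^3Q^2\rceil(r+1)$, obtaining a law $\nu$. For $\alpha\le m<\beta\le2m$, let $S_{\alpha\beta}$ be the set on which $\mu_{\alpha\beta}*\zeta$ exceeds $\nu*\zeta$. By exchangeability,
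\begin{equation}\label{eq:predict}
\E\,\dtv(\mu_{12}*\zeta,\nu*\zeta)=\E\,\frac1{m^2}\sum_{\alpha\le m<\beta\le 2m}\Bigl(\1\{Y_{\alpha\beta}+\zeta_{\alpha\beta}\in S_{\alpha\beta}\}-(\nu*\zeta)(S_{\alpha\beta})\Bigr).
\end{equation}
The family $(S_{\alpha\beta})$ is determined by $\pi$ and $O(m(r+1))$ blocks. So it belongs to a deterministic list of $\exp(O(K^2m(r+1)))$ families. Bound the average in \eqref{eq:predict} by its maximum over this list, which is a function of the noisy array alone. For independent blocks of law $\nu*\zeta$, Hoeffding's inequality bounds the expected maximum by $O(K\sqrt{(r+1)/m})\le1/Q$. By Proposition~\ref{prop:array}, the quantity \eqref{eq:predict} is therefore at most $3/Q$.

By \eqref{eq:w1} and Markov's inequality, the true array violates (a) with probability at most $T^{-9}$. Thus, outside an event of probability $O(T^{-3})$ determined by $\mathcal D$, the diagonal blocks satisfy (a), every $\mu_{\alpha\beta}$ gives mass at most $T^{-2}$ to violations of (a), and every $\mu_{\alpha\beta}*\zeta$ is within $T^{-2}$ of $\nu*\zeta$. Discard this event, and condition each $\mu_{\alpha\beta}$ to satisfy (a). The expected total cost of the conditioning is at most $s^2T^{-9}$. This defines the mixture. In it, each block plus $\zeta$ is within $2T^{-2}$ of $\nu*\zeta$.

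A shifted Poisson law has Fourier coefficient at most $\exp(-8|\Theta|^2/N_0)$ in absolute value when $|\Theta|>1$. The coefficient of $\zeta$ is $1-O(K|\Theta|n^{-1/2}/Q)$ by \eqref{eq:noise}. This proves (b). In the difference of two samples from $\nu$, the coefficient of $u^\ell E_{ab}$ equals $1$ with probability of order $K^{-6}$. The rest is independent of it and has expected norm $O(Kn^{-1/2})$, whereas $q^{-\ell/2}/K\ge K^2n^{-1/2}$. The noise has norm below $n^{-1/2}$ except with probability $O(K/Q)$. This proves (c).
\end{proof}

Now let $F$ consist of $T$ paths with $t$ vertices for each $1\le t\le K$. It has $s\le T^2$ free half-edges. On each path with $t<K$, choose two distinct free half-edges, one at each end. We call the corresponding sites $j,j'$ a \emph{pair of type $t$}, and let $\Jj$ and $\Jj'$ be the sets of first and second members of pairs. On each path with $K$ vertices choose one free half-edge, and let $\Ss$ be the set of these $T$ \emph{single} sites.

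Insert $F$ into $\tau_0$, and apply Proposition~\ref{prop:indep} to $\tau_0$ with $Q=T^{C_1}$. The absolute constant $C_1\ge 20$ is chosen in the proof of Lemma~\ref{lem:bias}. By Lemma~\ref{lem:insert}, the law of $\pi$ for a uniform pairing on $n$ vertices is within $O(1/T)$ of a mixture of laws given by
\begin{equation}\label{eq:model}
\Ee(2\pi)=Z_0\det(I+\Sigma Y)=Z_0\det\Sigma\,\det(\Sigma^{-1}+Y),
\end{equation}
where $Z_0$ is a deterministic square and $Y$ is as in Proposition~\ref{prop:indep}. By Lemma~\ref{lem:algebra}(c), this equation does define $\pi\in uR$. We call each such law a \emph{product model}. By Lemma~\ref{lem:insert}(c) and a Neumann series, every outcome of a product model satisfies
\begin{equation}\label{eq:near}
(\Sigma^{-1}+Y)^{-1}=(I+\Sigma Y)^{-1}\Sigma=\Sigma+O(T^Cn^{-1/2}).
\end{equation}

\subsection{The bias of a bilinear form}
Fix a product model. Call the sites of $\Ss\cup\Jj\cup\Jj'$ \emph{active}, and condition on all blocks that involve another site. Let $M$ be the Schur complement of $\Sigma^{-1}+Y$ on the active sites. Then $M$ is even and equals the restriction of $Y$ plus a deterministic matrix. Also, $\Ee(2\pi)$ is a deterministic unit times $\det M$.

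The restriction of $\Sigma$ to the active sites is block diagonal. It has a block $J$ for each single site and a block $\left(\begin{smallmatrix}J&-u^tI\\-u^tI&J\end{smallmatrix}\right)$ for each pair, and the inverses of these blocks are $O(1)$. By \eqref{eq:near}, $M^{-1}$ is within $O(T^Cn^{-1/2})$ of this restriction, and so $M$ is within $O(T^Cn^{-1/2})$ of its inverse. For $U\subseteq\Ss$, let $G^U$ be the inverse of $M$ with the sites of $U$ deleted. It follows that
\begin{equation}\label{eq:G}
G^U_{\alpha\beta}=\Sigma_{\alpha\beta}+O(T^Cn^{-1/2}),\qquad M_{\alpha i}=\Sigma_{\alpha i}+O(T^Cn^{-1/2})\quad(i\in\Ss).
\end{equation}
The exponents here do not depend on $Q$.

Fix $\alpha_0\in\Ss$. Let $y$ be a column of independent blocks supported on $\Jj'$, where $y_{j'}$ is distributed as $Y_{j'\alpha_0}-Y'_{j'\alpha_0}$. For $\alpha_0,\alpha\in U\subseteq\Ss$, let $x$ be a column of independent blocks supported on $(\Ss\cup\Jj)\setminus U$, where $x_i$ is distributed as $Y_{i\alpha}-Y'_{i\alpha}$. With $x$, $y$, and $G^U$ independent, define
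\[
\bb(U,\alpha,\Theta)=\E\,e\bigl(\Theta(x\tp G^Uy)\bigr).
\]
Both $x$ and $y$ are differences of independent copies. Hence the average over $x$, or over $y$, of any additive character lies in $[0,1]$. We use this positivity repeatedly.

\begin{lemma}\label{lem:bias}
If $|\Theta|\ge nT^{-1/4}$, then $\bb(\{\alpha_0\},\alpha_0,\Theta)\le e^{-K^5/2}$.
\end{lemma}
\begin{proof}
Fix $U$ with $|U|\le K+1$ and $\alpha\in U$, and let $|\Theta|$ be attained at $u^kE_{ab}$. We bound $\bb(U,\alpha,\Theta)$ directly when $|\Theta|\le n^{3/2}$. Otherwise we reduce $|\Theta|$ by deleting a single site.

\emph{Case 1: $nT^{-1/4}\le|\Theta|\le n^{3/2}$.} Given $G^U$ and $y$, the average over $x$ is
\begin{equation}\label{eq:prod}
\prod_{i\in(\Ss\cup\Jj)\setminus U}\bigl|\E e(\Theta_i(Y_{i\alpha}))\bigr|^2,\qquad\text{where }\Theta_i(X)=\Theta\bigl(X\tp(G^Uy)_i\bigr).
\end{equation}
For a pair $j,j'$ of type $t$, \eqref{eq:G} gives $(G^Uy)_j=-u^ty_{j'}+O(T^{C_2}/n)$ for an absolute constant $C_2$. Let $t$ be the largest integer with
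\[
q^{(t+\ell)/2}\le\min\bigl(|\Theta|T^{1/4}n^{-1/2},\ nT^{-C_2-1}\bigr).
\]
The right side lies between $\sqrt n$ and $n$, so $1\le t<K$. Call a pair of this type good if $\|y_{j'}-u^\ell E_{bb}\|\le q^{-\ell/2}/K$. For a good pair, $(G^Uy)_j$ is within $\frac12q^{-(t+\ell)/2}$ of $-u^{t+\ell}E_{bb}$. By \eqref{eq:mult},
\[
\tfrac12T^{-1/4}\le|\Theta_j|/\sqrt n\le T^{C_2+2}.
\]
Take $C_1=2C_2+20$. By Proposition~\ref{prop:indep}(b), each good pair contributes a factor at most $1-T^{-3/4}$ to \eqref{eq:prod}. By part (c), the $T$ pairs are good independently with probability at least $K^{-7}$. Therefore
\[
\bb(U,\alpha,\Theta)\le(1-K^{-7}T^{-3/4})^T\le e^{-K^5}.
\]

\emph{Case 2: $|\Theta|>n^{3/2}$.} For $\Ii\subseteq(\Ss\cup\Jj)\setminus U$, let $x_\Ii$ be the restriction of $x$ to $\Ii$, and let $\bb(\Ii)=\E e(\Theta(x_\Ii\tp G^Uy))$. By \eqref{eq:prod}, this lies in $(0,1]$ and decreases as $\Ii$ grows. There are at least $T/2$ single sites outside $U$. Removing them one at a time, we see that either
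\[
\bb(U,\alpha,\Theta)\le(1-K^{-7}/2)^{T/2}\le e^{-K^5},
\]
or there are $\Ii$ and $i\in\Ss\setminus(U\cup\Ii)$ with $\bb(\Ii\cup\{i\})\ge(1-K^{-7}/2)\bb(\Ii)$. Assume the latter.

Let $\phi(\delta)$ be the expectation defining $\bb(\Ii\cup\{i\})$, conditioned on $x_i=\delta$. By positivity, $0\le\phi(\delta)\le\bb(\Ii)$. Proposition~\ref{prop:indep}(c) then yields a value $\delta$ with
\[
\|\delta-u^\ell E_{aa}\|\le q^{-\ell/2}/K,\qquad\phi(\delta)\ge\bb(\Ii)/2.
\]

Put $G'=G^{U\cup\{i\}}$ and $g=G^U_{ii}$. Let $v$ be block column $i$ of $M$, restricted to the sites outside $U\cup\{i\}$. It is independent of $G'$. Away from site $i$, the Schur complement formula gives $G^U=G'+G'vgv\tp G'$ and $G^U_{i\cdot}=-gv\tp G'$. Hence
\[
\phi(\delta)=\E\,e\bigl(\Theta(x_\Ii\tp G'y)+\Theta(Dv\tp G'y)\bigr),\qquad D=(x_\Ii\tp G'v-\delta\tp)g.
\]
By \eqref{eq:G}, $D$ always lies in the set $\mathcal N$ of matrices over $R$ within $\frac12q^{-\ell/2}$ of $-u^\ell E_{aa}J$. Note that $E_{aa}J$ is a matrix unit $E_{aa'}$. Let $\mathcal N_1\supseteq\mathcal N$ be the set of all $2\times2$ matrices over $R$ of norm at most $1$, so that $|\mathcal N_1|=e^{O(K^2)}$.

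The matrix $D$ does not depend on $y$, and for every fixed $D$ the average over $y$ is nonnegative. So we get an upper bound by replacing the random $D$ with a sum over all deterministic $D\in\mathcal N$. In each term, $x_\Ii$ and $v$ are independent given $(G',y)$. Write
\[
w=\E_x\,e\bigl(\Theta(x_\Ii\tp G'y)\bigr)\in[0,1],\qquad w_D=\E_v\,e\bigl(\Theta(Dv\tp G'y)\bigr).
\]
Then $|w_D|^2$ is a product over the blocks of $v$. Dropping the factors from $\Jj'$ and comparing with \eqref{eq:prod} gives
\[
\E|w_D|^2\le\bb_*:=\max_{D\in\mathcal N}\bb\bigl(U\cup\{i\},i,\Theta(D\,\cdot)\bigr).
\]
By Cauchy--Schwarz and $w^2\le w$,
\begin{equation}\label{eq:step}
\bb(\Ii)/2\le\sum_{D\in\mathcal N}\E[w\,w_D]\le|\mathcal N_1|\sqrt{\bb_*\,\E w}.
\end{equation}

To bound $\E w$, we run the same argument backwards. We have
\[
x_\Ii\tp G'y=x_\Ii\tp G^Uy+D'G^U_{i\cdot}y,\qquad D'=-x_\Ii\tp G^U_{\cdot i}\,g^{-1},
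\]
and $D'\in\mathcal N_1$ by \eqref{eq:G}. Again replace $D'$ by a sum over its possible values. In each term, averaging first over $x$ shows that the term is at most $\bb(\Ii)$. So $\E w\le|\mathcal N_1|\bb(\Ii)$. Substituting into \eqref{eq:step} and squaring, we obtain
\[
\bb(U,\alpha,\Theta)\le\bb(\Ii)\le4|\mathcal N_1|^3\,\bb_*=e^{O(K^2)}\bb_*.
\]

By \eqref{eq:mult}, each frequency appearing in $\bb_*$ has size between $n$ and $|\Theta|/q$. Starting from $U=\{\alpha_0\}$, we therefore reach the bound $e^{-K^5}$ after at most $K$ steps. The steps cost a total factor $e^{O(K^3)}$.
\end{proof}

\subsection{Invariance under small shifts}
The next lemma turns Fourier decay into smoothness. The shift may depend on the point, which we need because $\pi$ is a nonlinear function of $M$. Let $\Omega$ be the set of frequencies $(\theta,\theta')$ on $R\times R^2$ that vanish on multiples of $10q^K$. Its size is $e^{O(K^2)}$.

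\begin{lemma}\label{lem:bernstein}
Let $p$ be a probability mass function on $R\times R^2$, supported where all three entries have norm at most $2$. Let $\Xi\ge1$ and $\rho\le1/(K\Xi)$. Then
\[
\sum_{(x,x')\in\operatorname{supp}p}\ \max_{z\in R,\,\|z\|\le\rho}|p(x+z,x')-p(x,x')|=O(K\rho\,\Xi+\eps),
\]
where $\eps$ is the sum of $|\hat p(\theta,\theta')|$ over $(\theta,\theta')\in\Omega$ with $|\theta|\ge\Xi$.
\end{lemma}
\begin{proof}
Reduction modulo $10q^K$ is injective on elements of norm at most $3$, so we may work in this finite quotient. Write $p=p_0+p_1$, where $p_1$ contains the frequencies with $|\theta|\ge\Xi$. Then $|p_1|\le\eps/|\Omega|$ pointwise. So $p_1$ contributes at most $2\eps$, and $\|p_0\|_1\le1+\eps$.

The function $p_0$ is a trigonometric polynomial in the coefficients $x_k$, with frequencies at most $\delta_k=\Xi q^{-k/2}$ in $x_k$. A shift $z$ has $|z_k|\le\rho q^{k/2}$, so it moves only coordinates with $\delta_k\le1/K$. In such a coordinate, differentiation has norm $O(\delta_k)$ on these polynomials, for the $\ell^1$ norm on the integer points. Indeed, it is convolution with $t\mapsto\delta_k^2\varphi'(\delta_kt)$ on $\ZZ$, where $\varphi$ is a fixed Schwartz function whose Fourier transform is $1$ on $[-1,1]$ and vanishes off $[-2,2]$. Expanding $p_0(x+z,x')$ in its Taylor series, we see that $p_0$ contributes at most $(e^{O(K\rho\,\Xi)}-1)\|p_0\|_1$.
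\end{proof}

In the next two propositions, $\pi$ is the vector of prime cycle counts of a uniform pairing. The first treats all scales from the lattice spacing to slightly above $1/n$.

\begin{prop}\label{prop:fine}
If $a\in uR$ and $\|a\|\le T^{1/8}/n$, then $\dtv(\pi,\pi+a)=O(T^{-1/10})$.
\end{prop}
\begin{proof}
It is enough to prove this in a product model, conditioned as above. Let $G=G^{\{\alpha_0\}}$, and let $v$ be block column $\alpha_0$ of $M$ without its diagonal block. Put
\[
X=M_{\alpha_0\alpha_0}-v\tp Gv=J+O(T^Cn^{-1/2}).
\]
This matrix is even, so $X_{11}X_{22}=4w$ with $w\in uR$. Given $G$, the series $\Ee(2\pi)$ is a fixed unit times $X_{12}^2-4w$. Let $p$ be the conditional mass function of $(X_{12},(X_{11},X_{22}))$ given $G$.

Consider a frequency $\Psi(X)=\theta(X_{12})+\theta_1(X_{11})+\theta_2(X_{22})$ with $|\theta|\ge\Xi:=nT^{-1/4}$. Split $v$ into its part on $\Jj'$ and the rest, and apply Cauchy--Schwarz once for each part. This gives
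\[
|\hat p(\Psi)|^4\le\E_{x,y}\,e\bigl(\Psi(x\tp Gy+y\tp Gx)\bigr)=\E_{x,y}\,e\bigl(\Theta(x\tp Gy)\bigr),
\]
where $\Theta(D)=\Psi(D+D\tp)$. Since $\Theta(fE_{12})=\theta(f)$, we have $|\Theta|\ge\Xi$. By Lemma~\ref{lem:bias}, $\E|\hat p(\Psi)|\le e^{-K^5/8}$. Thus the quantity $\eps$ of Lemma~\ref{lem:bernstein} has expectation at most $e^{-K^4}$.

By two applications of Lemma~\ref{lem:algebra}(b), the formula
\[
\Phi_w(x)=\sqrt{\Ee(a)^2(x^2-4w)+4w}
\]
defines an injection of $1+uR$ into itself. Replacing $X_{12}$ by $\Phi_w(X_{12})$ changes $\pi$ to $\pi+a$. On the support of $p$, both $x-1$ and $w$ are small, so $\Phi_w(x)=x+O(\|a\|)$ by Lemma~\ref{lem:algebra}(a). The conditional distance between $\pi$ and $\pi+a$ is therefore at most
\[
\sum_{(x,x')\in\operatorname{supp}p}|p(\Phi_w(x),x')-p(x,x')|=O(KT^{-1/8}+\eps)
\]
by Lemma~\ref{lem:bernstein}. Averaging over $G$ completes the proof.
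\end{proof}

Above the scale $1/n$ we can linearize the determinant. This carries us slightly past $n^{-1/2}$, where Stein's method takes over.

\begin{prop}\label{prop:medium}
If $a\in uR$ and $\|a\|\le T^{1/8}n^{-1/2}$, then $\dtv(\pi,\pi+a)=O(T^{-1/10})$.
\end{prop}
\begin{proof}
In a product model, condition on all blocks except the $Y_{jj'}$ belonging to pairs and their transposes. Fix one possible outcome $Y^\circ$, with corresponding vector $\pi^\circ$. Let $t(j)$ be the type of the pair $j,j'$, and put
\[
X=\sum_{j\in\Jj}u^{t(j)}\tr(Y_{jj'}-Y^\circ_{jj'}).
\]
By \eqref{eq:model} and \eqref{eq:near},
\begin{align*}
\Ee(2\pi-2\pi^\circ)&=\det\bigl(I+(\Sigma^{-1}+Y^\circ)^{-1}(Y-Y^\circ)\bigr)\\
&=1+\tr\Sigma(Y-Y^\circ)+O(T^C/n)=1-2X+O(T^C/n).
\end{align*}
By Lemma~\ref{lem:algebra}(a), $\pi=\pi^\circ+X+O(T^{C_3}/n)$ for an absolute integer $C_3$.

Let $|\theta|\ge\Xi:=\sqrt n\,T^{-1/4}$. Choose $1\le t<K$ with $\Xi/\sqrt q\le q^{-t/2}|\theta|\le\Xi$. The frequency $D\mapsto\theta(u^t\tr D)$ has size $q^{-t/2}|\theta|$. Applying Proposition~\ref{prop:indep}(b) to the $T$ pairs of type $t$ gives $|\E e(\theta(X))|\le\exp(-T^{1/4})$. Lemma~\ref{lem:bernstein}, with $x'=0$, then gives $\dtv(X,X+a)=O(T^{-1/10})$.

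Put $\sigma=T^{C_3+1}/n$. By \eqref{eq:noise}, $\pi+\zeta_\sigma$ is within $O(1/T)$ of $\pi^\circ+X+\zeta_\sigma$. Averaging over the conditioning and the mixture, we obtain for the uniform pairing that
\[
\dtv(\pi+\zeta_\sigma,\ \pi+a+\zeta_\sigma)=O(T^{-1/10}).
\]
Finally, $\|\zeta_\sigma\|\le T^{C_3+3}/n$ except with probability $1/T$. Proposition~\ref{prop:fine}, with $T^{8(C_3+3)}$ in place of $T$, shows that $\dtv(\pi,\pi+\zeta_\sigma)=O(1/T)$.
\end{proof}

\begin{thm}\label{thm:main}
There is an absolute constant $c>0$ with the following property. Fix $d\ge3$, and let $\pi_k$ be the number of prime cycles of length $k$ in a uniformly random simple $d$-regular graph on $n$ vertices. Let the $\Pi_k$ be independent Poisson variables with means $(d-1)^k/2k$. For all sufficiently large $n$ with $nd$ even,
\[
\dtv\bigl((\pi_k)_{3\le k\le n^c},\ (\Pi_k)_{3\le k\le n^c}\bigr)\le n^{-c}.
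\]
The same bound holds in the pairing model, for the lengths $1\le k\le n^c$.
\end{thm}
\begin{proof}
Start with the pairing model, and let $\sigma=T^{1/16}n^{-1/2}$. Proposition~\ref{prop:medium} and \eqref{eq:noise} give $\dtv(\pi,\pi+\zeta_\sigma)=O(KT^{-1/16})$. Proposition~\ref{prop:coarse} gives $\dtv(\pi+\zeta_\sigma,\Pi+\zeta_\sigma)\le K^CT^{-1/16}$. The shift bound for Poisson variables gives $\dtv(\Pi+\zeta_\sigma,\Pi)=O(K^{3/2}\sigma)$.

Take $T$ to be a fixed power of $K$, large enough that the sum of these bounds is at most $K^{-2}$. This determines all the moderate quantities in the proof, and with them $c$. Since $\P[\Pi_1=\Pi_2=0]$ is a positive constant, conditioning both vectors on the vanishing of their first two coordinates leaves the distance $O(K^{-2})$. This is at most $n^{-c}$ for large $n$.
\end{proof}

\section{Consequences for the eigenvalues of random regular graphs}\label{sec:eig}
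In this section the graph is a uniformly random simple $d$-regular graph, $n$ is large, and $c$ is the constant of Theorem~\ref{thm:main}. By \eqref{eq:trace}, that theorem gives an exact description of all linear eigenvalue statistics of degree up to $n^c$ at once. It extends the description in \cite[Section~4]{Joh} from logarithmic to polynomial degree.

\begin{cor}
The graph can be coupled with $(\Pi_j)_{j\ge3}$ so that, with probability at least $1-n^{-c}$, every polynomial $f=a_0+\sum_{1\le k\le n^c}a_k\Gamma_k$ satisfies
\[
\sum_{i=1}^nf(\lambda_i)=n\int f\,d\mu_d+\sum_{1\le k\le n^c}a_kq^{-k/2}\sum_{j\mid k,\ j\ge3}2j\Pi_j.
\]
\end{cor}

Because there is no error term in this identity, it also determines the arithmetic of the characteristic polynomial. Write $\det(xI-A)=\sum_k\gamma_kx^{n-k}$.

\begin{cor}\label{cor:mod}
Let $m\ge2$ and $k_0\ge3$ be integers, which may depend on $n$. The vector $(\pi_k\bmod m)_{k_0\le k\le n^c}$ is within $n^{-c}+O(m\sqrt{k_0}\,q^{-k_0/2})$ of uniform in total variation. If $m$ is odd, the same holds for $(\gamma_k\bmod m)_{k_0\le k\le n^c}$.
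\end{cor}
\begin{proof}
By the shift bound, $\Pi_k\bmod m$ is within $O(m\sqrt k\,q^{-k/2})$ of uniform. With Theorem~\ref{thm:main}, this proves the first claim. The last determinant in \eqref{eq:ihara} is $\sum_k\gamma_ku^k(1+qu^2)^{n-k}$. Comparing coefficients shows that $\gamma_k+2\pi_k$ is an integer determined by $n$, $d$, and the $\pi_j$ with $j<k$. The second claim follows by revealing the Poisson variables in order.
\end{proof}

\begin{cor}\label{cor:cospectral}
All but a fraction $2n^{-c}$ of the $d$-regular graphs on $n$ labeled vertices are cospectral with at most a fraction $q^{-n^{2c}/5}$ of these graphs.
\end{cor}
\begin{proof}
Cospectral graphs have the same prime cycle counts. Every atom of $(\Pi_k)_{3\le k\le K}$ has mass at most $\prod_{k=3}^K\sqrt{2k}\,q^{-k/2}\le\frac12q^{-n^{2c}/5}$. By Theorem~\ref{thm:main}, the values that are more than twice as likely for $(\pi_k)$ as for $(\Pi_k)$ have total probability at most $2n^{-c}$.
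\end{proof}

Finally, the largest eigenvalues prevent the approximation from holding much beyond length $n^{1/3}$. We use the edge universality theorem of Huang, McKenzie, and Yau \cite[Theorem~1.2]{HMY}: for fixed $d$, a positive constant multiple of $n^{2/3}(\lambda_2-2\sqrt q)$ converges in law to the Tracy--Widom distribution for the GOE.

\begin{prop}\label{prop:fail}
If $r\ge4n^{1/3}\log n$, then the total variation distance between $(\pi_k)_{3\le k\le r}$ and $(\Pi_k)_{3\le k\le r}$ is bounded away from zero as $n\to\infty$.
\end{prop}
\begin{proof}
With probability bounded away from zero, $\lambda_2\ge2\sqrt q(1+n^{-2/3})$. Let $k$ be an even integer between $3n^{1/3}\log n$ and $4n^{1/3}\log n$. On this event $\Gamma_k(\lambda_2)\ge n^3$. Also $\Gamma_k(d)\ge q^{k/2}$, and $\Gamma_k\ge-2$ on $\RR$. By \eqref{eq:trace},
\[
q^{-k/2}\sum_{j\mid k,\ j\ge3}2j\pi_j-q^{k/2}\ge n^3-4n.
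\]
With $\Pi_j$ in place of $\pi_j$, the left side has mean $O(1)$ and variance $O(k)$, so the inequality has probability tending to zero.
\end{proof}

Thus the length at which the Poisson approximation breaks down lies between $n^c$ and $n^{1/3+o(1)}$. It remains open whether the upper exponent is the true one.

\end{document}
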